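\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\ir}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\EFP}{\mathrm{EFP}}
\newcommand{\BEFP}{\mathrm{BEFP}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}

\title{\bf Gaussian decay of boundary and bulk emptiness formation probabilities in the six-vertex model for all $\boldsymbol{\Delta<1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the probability that $m$ consecutive edges on the free boundary of the six-vertex model point upwards. Morin-Duchesne, Hagendorf and Cantini computed it at $\Delta=-\frac12$ and left its asymptotic behaviour at other anisotropies open. For every $\Delta<1$, we prove that it decays as $\exp(-\frac12\kappa m^2+o(m^2))$, with an explicit $\kappa$. We also prove that the bulk emptiness formation probability decays with the rate $\kappa$. For $-1\leqslant\Delta<1$, this establishes the rate predicted by Kitanine, Maillet, Slavnov and Terras, and by Korepin, Lukyanov, Nishiyama and Shiroishi.
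\end{abstract}

\noindent\textbf{Keywords:} XXZ spin chain, six-vertex model, emptiness formation probability, log-gas

\section{Introduction}

A long run of parallel spins is a rare event in the groundstate of the XXZ Hamiltonian
\begin{equation}
H=-\frac12\sum_{i=1}^N\big(\sigma_i^x\sigma_{i+1}^x+\sigma_i^y\sigma_{i+1}^y+\Delta\sigma_i^z\sigma_{i+1}^z\big),\qquad \Delta<1.
\end{equation}
We take the chain to be periodic and $N$ to be even. Let $\psi$ be the groundstate. It has zero magnetisation, and we choose its components $\psi_\alpha$ in this sector to be positive. The \emph{emptiness formation probability} and the \emph{boundary emptiness formation probability} are
\begin{equation}
\EFP_{N,m}=\frac{\sum_{\alpha:\,\alpha_1=\dots=\alpha_m=\uparrow}\psi_\alpha^2}{\sum_\alpha\psi_\alpha^2},\qquad
\BEFP_{N,m}=\frac{\sum_{\alpha:\,\alpha_1=\dots=\alpha_m=\uparrow}\psi_\alpha}{\sum_\alpha\psi_\alpha}.
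\end{equation}
In the six-vertex model, they measure a polarised segment in the bulk of an infinite cylinder and on the free end of a semi-infinite cylinder, respectively.

The boundary quantity was introduced by Morin-Duchesne, Hagendorf and Cantini \cite{MHC}. Their main theorem is a product formula for it at $\Delta=-\frac12$, for odd chains and for twisted even chains. As $N\to\infty$, it gives a Gaussian decay in $m$ with the rate $\frac34\log\frac43$. They point out that no general formula for the asymptotic behaviour is known, even as a conjecture.

For the bulk quantity, the Gaussian rate is known at $\Delta=0$ \cite{STN} and $\Delta=-\frac12$ \cite{KMST2}. A formula for $-1\leqslant\Delta<1$ was derived by a heuristic saddle-point argument in \cite{KMST3}, and conjectured, together with a power-law correction, in \cite{KLNS}. Crawford, Ng and Starr \cite{CNS} proved Gaussian upper and lower bounds whose constants do not match. Hydrodynamic computations of such rates, under physical assumptions, are developed in \cite{AK}, where a treatment of the XXZ chain is announced.

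In this article, we determine both rates for all $\Delta<1$. In the \emph{massless regime}, we write $\Delta=-\cos\pi\nu$ with $0\leqslant\nu<1$, and set
\begin{subequations}\label{kappa}
\begin{equation}
\kappa=\frac1{4\pi}\int_{-\infty}^\infty\log\Big(\frac{\nu\sinh x}{\sinh\nu x}\Big)\frac{\dd x}{\cosh(x/2)},
\end{equation}
where the ratio means $\sinh x/x$ for $\nu=0$. In the \emph{massive regime}, we write $\Delta=-\cosh\eta$ with $\eta>0$, and set
\begin{equation}
\kappa=\frac\eta2+\sum_{n=1}^\infty\frac{q^{2n}(1-q^{2n})}{n(1+q^{4n})},\qquad q=e^{-\eta}.
\end{equation}
\end{subequations}

\begin{theorem}\label{main}
Let $\Delta<1$. If $m\to\infty$ and $N/m\to\infty$, with $N$ even, then
\begin{equation}
\frac{\log\BEFP_{N,m}}{m^2}\to-\frac\kappa2,\qquad \frac{\log\EFP_{N,m}}{m^2}\to-\kappa.
\end{equation}
\end{theorem}

There is no upper restriction on $N$, so the theorem also covers the case where $N$ is sent to infinity first. At $\Delta=-\frac12$, we have $\kappa=\frac32\log\frac43$, which matches the rate of \cite{MHC}. For $\Delta<0$, we obtain a smaller error term for the thermodynamic limit $P_m=\lim_{N\to\infty}\EFP_{N,m}$.

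\begin{theorem}\label{sharp}
For each $\Delta<0$, we have $\log P_m=-\kappa m^2+O(m\log m)$.
\end{theorem}

Our proofs take two published Bethe-ansatz results as their starting point: the multiple-integral formula for $P_m$, and the behaviour of the free energy near zero magnetisation. The multiple integral contains an Izergin determinant, whose approximation is the main heuristic step in \cite{KMST3}. We remove this determinant exactly, and obtain a two-component log-gas. For $\Delta<0$, the resulting integrand is non-negative, and both bounds follow. For $0\leqslant\Delta<1$, positivity is lost. There, we prove the sharp upper bound for complex anisotropies, and the maximum principle carries the lower bound over from $\Delta<0$. A separate argument with height functions compares the boundary and bulk probabilities, uniformly in $N$.

Section~\ref{sec:model} introduces the model and states the two inputs. In Section~\ref{sec:gas}, we derive the log-gas and prove Theorem~\ref{sharp}. In Section~\ref{sec:comp}, we carry out the comparison and prove Theorem~\ref{main}. Section~\ref{sec:concl} lists the questions that remain open. Appendix~\ref{app} relates \eqref{kappa} to the formulas in the literature.

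\section{The XXZ spin chain and the six-vertex model}\label{sec:model}

Throughout, $C$ denotes a positive constant that depends only on $\Delta$ and may change from line to line.

\subsection{Height functions}

\paragraph{Notations.} A \emph{height function} on a rectangle $B\subset\mathbb Z^2$ is an integer-valued function $h$ with $|h(u)-h(v)|=1$ for neighbouring sites $u,v$. Up to an additive constant, it encodes a configuration of the six-vertex model. The spins in a row are the horizontal increments of $h$. Sums over height functions are taken modulo constants. Whenever we combine several height functions, we choose representatives with $h(u)\equiv u_1+u_2 \bmod 2$.

A unit square has the weight $c=\sqrt{2-2\Delta}$ if $h$ is constant on each of its diagonals, and the weight $1$ otherwise. We write $w(h)$ for the product of these weights, and $|B|$ for the number of unit squares. The weight is invariant under the lattice symmetries and under $h\mapsto-h$. The \emph{oscillation} of $h$ on a set is its maximum minus its minimum.

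\paragraph{The cylinder measures.} The row transfer matrix $T$ is symmetric and commutes with $H$ \cite{Bax}. Let $\Lambda_{N,M}$ be its largest eigenvalue in the sector $\sum_i\sigma_i^z=M$. By the Perron--Frobenius theorem, $T\psi=\Lambda_{N,0}\psi$.

Consider a finite cylinder of perimeter $N$, with free ends and zero magnetisation, so that $h$ is single-valued. Sending both ends to infinity gives a probability measure $\PP$. Keeping the lower end at the row $0$ gives a measure $\PP^+$. A configuration on the rows $0,\dots,n$, with spins $\alpha$ at the bottom and $\alpha'$ at the top, has the respective probabilities
\begin{equation}\label{band}
\frac{\psi_\alpha\psi_{\alpha'}}{\sum_\gamma\psi_\gamma^2}\,\frac{w(h)}{\Lambda_{N,0}^n},\qquad
\frac{\psi_{\alpha'}}{\sum_\gamma\psi_\gamma}\,\frac{w(h)}{\Lambda_{N,0}^n}.
\end{equation}
Both are at most $w(h)\Lambda_{N,0}^{-n}$. In terms of the event $E_m=\{h(m,0)-h(0,0)=m\}$, we have $\EFP_{N,m}=\PP(E_m)$ and $\BEFP_{N,m}=\PP^+(E_m)$.

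\paragraph{The free energy.} If $N\to\infty$ through even values and $M/N\to y$, then $N^{-1}\log\Lambda_{N,M}$ tends to a continuous, even and concave function $f(y)$ on $[-1,1]$ \cite{LW}. Set $p=2$ in the massless regime and $p=1$ in the massive regime. By \cite[Theorem~2]{DKKMT}, the ratio $(f(0)-f(y))/|y|^p$ has a finite positive limit as $y\to0$. Hence, there is a $c_0>0$ such that
\begin{equation}\label{free}
c_0|y|^p\leqslant f(0)-f(y)\leqslant C|y|^p,\qquad -1\leqslant y\leqslant1.
\end{equation}
This is our first input. We abbreviate $f=f(0)$.

\subsection{The multiple integral}

We treat the two regimes together. In the massless regime, we set
\begin{equation}
\eta=0,\qquad \cC=\mathbb R,\qquad \vartheta(x)=\sinh x,\qquad\Theta(x)=1.
\end{equation}
In the massive regime, we set
\begin{equation}
\nu=\frac{\ir\eta}\pi,\qquad\cC=\mathbb R\big/\tfrac{\pi^2}{\eta}\mathbb Z,\qquad
\vartheta(x)=\frac{\pi\,\vartheta_1(\eta x/\pi)}{\eta\,\vartheta_1'(0)},\qquad\Theta(x)=\frac{\vartheta_2(\eta x/\pi)}{\vartheta_2(0)},
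\end{equation}
where the Jacobi theta functions have the nome $q$. In both cases, we define
\begin{equation}
s(x)=\frac{\sinh\nu x}{\nu},\qquad \Pi(x)=s\big(x+\tfrac{\ir\pi}2\big)s\big(x-\tfrac{\ir\pi}2\big),\qquad\beta=\frac{\sin\pi\nu}\nu,
\end{equation}
with $s(x)=x$ and $\beta=\pi$ for $\nu=0$. The density of Bethe roots is $\rho(x)=1/(2\pi\cosh x)$ in the massless regime. In the massive regime, it is the sum of the translates of this function by the periods of $\cC$. Finally, let
\begin{equation}
\cD[\varphi](\lambda_1,\dots,\lambda_m)=\det_{j,l=1}^m\frac{\varphi^{(l-1)}(\lambda_j)}{(l-1)!}.
\end{equation}
Our second input is the following formula.

\begin{theorem}[Multiple integral \cite{KMT,KMST1}]\label{input}
For each $\Delta<1$, we have
\begin{equation}\label{KMST}
P_m=\frac1{m!}\int_{\cC^m}\frac{\prod_j\Pi(\lambda_j)^m}{\prod_{j<l}s(\lambda_l-\lambda_j+\ir\pi)\,s(\lambda_l-\lambda_j-\ir\pi)}\;\cD[1/\Pi](\lambda)\,\cD[\rho](\lambda)\,\dd^m\lambda.
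\end{equation}
\end{theorem}

Integral formulas for $P_m$ first appeared in \cite{JMMN,JM}. They were derived from the Bethe ansatz in \cite{KMT} and symmetrised in \cite{KMST1}. The condensation of the Bethe roots, on which this derivation relies, is proved in \cite{Koz}. For $|\Delta|<1$, \eqref{KMST} is \cite[eq.~(2.1)]{KMST3} with $\zeta=\pi\nu$ and the rapidities divided by $\nu$. The sign of $\Delta$ in that paper is opposite to ours.

\section{A two-component log-gas}\label{sec:gas}

In this section, we rewrite \eqref{KMST} as an integral without determinants. We then bound it from above for all $\Delta<1$, and from below for $\Delta<0$.

\subsection{Definition and properties}

Let
\begin{equation}\label{gk}
g(x)=\frac{\vartheta(x)}{s(x)},\qquad k(x)=\frac{s(x)^2}{s(x+\ir\pi)s(x-\ir\pi)}=e^{-2\eta}\,\frac{g(x+\ir\pi)g(x-\ir\pi)}{g(x)^2}.
\end{equation}
The last equality follows from $\vartheta(x+\ir\pi)\vartheta(x-\ir\pi)=e^{2\eta}\vartheta(x)^2$. The gas has $m$ particles, with positions $x_j$ and labels $\sigma_j=\pm1$. Its weight is $G L_\sigma$, where
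\begin{equation}
G(x)=\frac{\prod_{j<l}g(x_l-x_j)}{\prod_jg(x_j)^m},\qquad L_\sigma(x)=\prod_{\substack{j<l\\ \sigma_j=\sigma_l}}k(x_l-x_j).
\end{equation}

In the massless formulas, we also allow $\nu$ to lie in the disc
\begin{equation}
\Omega=\{\nu:\re(1/\nu)>1\}=\{\nu:|\nu-\tfrac12|<\tfrac12\}.
\end{equation}
All our estimates for such $\nu$ are uniform on compact subsets of $\Omega$.

\paragraph{Growth.} In all cases, $g$ is even, holomorphic for $|\im x|\leqslant\pi$, and non-zero for $|\im x|<\pi$. The function $k$ is bounded on the real line. In the massless case, $|g(x)|$ is at most a constant times $e^{(1-\re\nu)|\re x|}$ for $|\im x|\leqslant\pi$, and at least a constant times this function for $|\im x|\leqslant\pi/2$. For $\nu=0$, both bounds are to be divided by $1+|x|$. The triangle inequality then gives
\begin{equation}\label{decay}
|G(x)|\leqslant C^{m^2}\prod_j(1+|x_j|)^m e^{-(1-\re\nu)|\re x_j|},\qquad|\im x_j|\leqslant\frac\pi2.
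\end{equation}

\paragraph{Fourier representation.} For $|\im x|<\pi$, we have
\begin{equation}\label{fourier}
\log g(x)=\int_0^\infty(1-\cos\omega x)\,\dd\mu(\omega),
\end{equation}
where, in the massless and massive cases respectively,
\begin{equation}
\dd\mu=\Big(\frac1{e^{\pi\omega}-1}-\frac1{e^{\pi\omega/\nu}-1}\Big)\frac{2\,\dd\omega}{\omega},\qquad
\mu=\sum_{n\geqslant1}\frac{2\,\delta_{2n\eta/\pi}}{n(e^{2n\eta}-1)}.
\end{equation}
The term containing $\nu$ is absent for $\nu=0$. The first formula follows from the product for $\sinh$ and the identity $\log(1+x^2/a^2)=2\int_0^\infty(1-\cos\omega x)e^{-a\omega}\dd\omega/\omega$. The second follows from
\begin{equation}\label{gprod}
g(x)=\prod_{j\geqslant1}\frac{(1-q^{2j}e^{2\nu x})(1-q^{2j}e^{-2\nu x})}{(1-q^{2j})^2}.
\end{equation}
For $\nu\in\Omega$, we have $|e^{\pi\omega/\nu}-1|>e^{\pi\omega}-1$. Thus, \emph{$\re\mu$ is a positive measure in every case}.

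The probability density $\varrho(x)=1/(2\pi\cosh(x/2))$ has the Fourier transform $\sech\pi\omega$. Both formulas \eqref{kappa} therefore read
\begin{equation}\label{kappamu}
\kappa=\frac\eta2+\frac12\int_0^\infty(1-\sech\pi\omega)\,\dd\mu(\omega).
\end{equation}
In particular, $\kappa$ extends holomorphically to $\nu\in\Omega$.

\subsection{Removing the determinants}

We use the entire function
\begin{equation}\label{chi}
\chi(z)=\frac2{\sqrt{\pi m}}\int_{-\infty}^ze^{-u^2/m}\,\dd u,
\end{equation}
which satisfies $\chi(z)+\chi(-z)=2$. Integrating along a horizontal line, we find for $0\leqslant a\leqslant1$ and $|\im z|\leqslant\pi m/2$ that
\begin{equation}\label{chibound}
|\chi(z)|\,e^{-a\re z}\leqslant\frac{2e^{(\im z)^2/m}}{\sqrt{\pi m}}\int_{-\infty}^{\re z}e^{-u^2/m-au}\,\dd u\leqslant e^{Cm}.
\end{equation}

\begin{proposition}\label{prop:gas}
Write $X=\sum_jx_j$ and $d=\sum_j\sigma_j$. In the massless regime,
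\begin{equation}\label{gas}
P_m=\frac1{(2\pi\beta)^m\,m!}\sum_{\sigma\in\{\pm1\}^m}\int_{\cC^m}\chi\big(X+\tfrac{\ir\pi d}2\big)\,e^{-\nu(X+\ir\pi d)}\,\Theta(X)\,G(x)L_\sigma(x)\,\dd^mx.
\end{equation}
For every $\Delta<0$, including the massive regime, \eqref{gas} holds with $\chi$ replaced by $1$.
\end{proposition}

\begin{proof}
First, we transform the integrand of \eqref{KMST}. Let $\varphi(z)=e^{-\nu z}/s(z)$. We have
\begin{equation}
\frac1{\Pi(\lambda)}=\frac\ir\beta\sum_{\sigma=\pm1}\sigma\,\varphi\big(\lambda+\tfrac{\ir\pi\sigma}2\big),\qquad
\rho\big(x+\tfrac{\ir\pi\sigma}2\big)=-\frac{\ir\sigma}{2\pi}\,\frac{\Theta(x)}{\vartheta(x)}.
\end{equation}
In the massive regime, the second identity holds because both sides are periodic, change sign under $x\to x+\ir\pi$, and have the same simple poles and residues. The confluent forms of the Cauchy and Frobenius determinants are
\begin{equation}
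\cD[\varphi](z)=e^{-\nu\sum_j z_j}\frac{\prod_{j<l}s(z_l-z_j)}{\prod_js(z_j)^m},\qquad
\cD[\Theta/\vartheta](x)=\Theta(X)\frac{\prod_{j<l}\vartheta(x_l-x_j)}{\prod_j\vartheta(x_j)^m}.
\end{equation}
We expand $\cD[1/\Pi]$ into $2^m$ terms by linearity in its rows. In the term labelled by $\sigma$, we set $\lambda_j=x_j+\ir\pi\sigma_j/2$ and $z_j=x_j+\ir\pi\sigma_j$. The numerical factors combine to $(2\pi\beta)^{-m}$. Since $\Pi(\lambda_j)=s(x_j)s(z_j)$, the particle $j$ contributes $g(x_j)^{-m}$. With $x=x_l-x_j$, the pair $j<l$ contributes
\begin{equation}
\frac{s(x)\vartheta(x)}{s(x+\ir\pi)s(x-\ir\pi)}=g(x)k(x)\qquad\text{or}\qquad
\frac{s(x+2\ir\pi\sigma_l)\vartheta(x)}{s(x+2\ir\pi\sigma_l)s(x)}=g(x),
\end{equation}
for equal or opposite labels respectively. The integrand of \eqref{KMST} is therefore the sum over $\sigma$ of
\begin{equation}\label{term}
(2\pi\beta)^{-m}e^{-\nu(X+\ir\pi d)}\Theta(X)G(x)L_\sigma(x),\qquad x_j\in\cC-\tfrac{\ir\pi\sigma_j}2.
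\end{equation}

Second, we check that the terms can be integrated separately. This is clear in the massive regime. For $0\leqslant\nu<\frac12$, it follows from \eqref{decay}. For general $0\leqslant\nu<1$, the terms become integrable after multiplication by $\chi(\sum_j\lambda_j)$, by \eqref{decay} and \eqref{chibound}. Inserting this factor does not change \eqref{KMST}, because its integrand is even under $\lambda\to-\lambda$ and $\chi(z)+\chi(-z)=2$.

Third, we move the contours. We shift all the $x_j$ with $\sigma_j=1$ simultaneously to $\cC$, and then all those with $\sigma_j=-1$. During these shifts, the arguments of $k$ stay real, $|\im x_j|\leqslant\pi/2$, and $|\im(x_l-x_j)|\leqslant\pi$. No singularity is met, and the same bounds control the integrand at infinity. In the massive regime, \eqref{term} is periodic in each variable, so there are no boundary terms.
\end{proof}

By \eqref{decay} and \eqref{chibound}, the right-hand side of \eqref{gas} defines a holomorphic function $P_m(\nu)$ on $\Omega$.

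\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
For each $\Delta<1$, and locally uniformly for $\nu\in\Omega$, we have
\begin{equation}
\log|P_m|\leqslant-m^2\re\kappa+O(m\log m).
\end{equation}
\end{proposition}

\begin{proof}
We first regularise the zero of $k$. For $\pi/2\leqslant\theta<\pi$ and real $x$, let
\begin{equation}\label{ktheta}
k_\theta(x)=\frac{g(x+\ir\theta)g(x-\ir\theta)}{g(x)^2}=\exp\Big(-2\int_0^\infty(\cosh\theta\omega-1)\cos\omega x\,\dd\mu(\omega)\Big).
\end{equation}
We claim that
\begin{equation}\label{kreg}
|k(x)|\leqslant e^{-2\eta+C(\pi-\theta)}|k_\theta(x)|.
\end{equation}
In the massless case, this follows from $|\sinh(x\pm\ir\pi)|\leqslant|\sinh(x\pm\ir\theta)|$ and the boundedness of $s'/s$ for $\pi/2\leqslant|\im x|\leqslant\pi$. In the massive case, only one factor of \eqref{gprod} vanishes on each of the lines $\im x=\pm\pi$. To this factor, we apply $|1-re^{\ir\alpha}|\geqslant\sqrt r\,|1-e^{\ir\alpha}|$. The product of the other factors has a bounded logarithmic derivative.

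We now take $\theta=\pi-1/m$. For real positions, let $S_\pm(\omega)=\sum_{\sigma_j=\pm1}e^{\ir\omega x_j}$ and $S=S_++S_-$. From \eqref{fourier}, we obtain
\begin{equation}\label{logG}
\log G=-\frac12\int_0^\infty|m-S|^2\,\dd\mu.
\end{equation}
At least $m^2/4-m/2$ pairs have equal labels. Hence, \eqref{ktheta} and \eqref{kreg} give
\begin{equation}
\log|L_\sigma|\leqslant-\frac{\eta m^2}2-\int_0^\infty(\cosh\theta\omega-1)\big(|S_+|^2+|S_-|^2\big)\,\dd\re\mu-\frac m2\log|k_\theta(0)|+Cm.
\end{equation}
Here $\log|k_\theta(0)|=O(\log m)$, as $g$ has simple zeros at $\pm\ir\pi$. Next, we use $|S_+|^2+|S_-|^2\geqslant\frac12|S|^2$ and, with $\gamma=\cosh\theta\omega$, the identity
\begin{equation}
|m-S|^2+(\gamma-1)|S|^2=\gamma\,|S-m/\gamma|^2+m^2(1-1/\gamma).
\end{equation}
Since $\re\mu$ is positive, we find
\begin{equation}\label{pointwise}
\log|GL_\sigma|\leqslant-\frac{m^2}2\Big(\eta+\int_0^\infty(1-\sech\theta\omega)\,\dd\re\mu\Big)+O(m\log m)=-m^2\re\kappa+O(m\log m),
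\end{equation}
uniformly in $x$ and $\sigma$.

In the massive regime, $\cC$ is compact and the result follows. In the massless case, we write $|GL_\sigma|=|GL_\sigma|^{1-1/m}|GL_\sigma|^{1/m}$ and apply \eqref{pointwise} to the first factor. By \eqref{decay}, the integral of the second factor is at most $(Cm^2)^m$. The remaining factors in \eqref{gas} are at most $e^{Cm}$, by \eqref{chibound}.
\end{proof}

\subsection{Positivity and the lower bound}

For $0<\nu<\frac12$, the terms of \eqref{gas} carry the phases $e^{-\ir\pi\nu d}$. The next lemma shows that these cost only an exponential factor. It relies on a theorem of Borcea and Br\"and\'en \cite{BB}: if $A$ is positive semidefinite and $A'$ is Hermitian, then $\sum_I\det(zA_I)\det(-A'_{I^c})$ has only real zeros, unless it vanishes identically. Here $A_I$ is the principal submatrix indexed by $I$.

\begin{lemma}\label{lem:phase}
For $0\leqslant\nu<\frac12$ and real positions, $\sum_\sigma e^{-\ir\pi\nu d}L_\sigma\geqslant(\cos\pi\nu)^m\sum_\sigma L_\sigma$.
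\end{lemma}

\begin{proof}
By continuity, we may assume that the positions are distinct. The matrix $A_{jl}=s(\ir\pi)/s(x_j-x_l+\ir\pi)$ is Hermitian. By Cauchy's formula, $\det A_I$ is the product of $k(x_l-x_j)$ over the pairs in $I$. This is positive, so $A$ is positive definite. By the theorem just quoted,
\begin{equation}
R(z)=\sum_Iz^{|I|}\det A_I\det A_{I^c}=\sum_\sigma z^{(m+d)/2}L_\sigma
\end{equation}
has only real zeros. It is monic and palindromic, with positive coefficients. It is therefore a product of factors $z+1$ and $z^2+Yz+1$ with $Y\geqslant2$. At $z=e^{-2\ir\pi\nu}$, their contributions to $z^{-m/2}R(z)/R(1)$ are $\cos\pi\nu$ and $(Y+2\cos2\pi\nu)/(Y+2)\geqslant\cos^2\pi\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
By Proposition~\ref{prop:upper}, only the lower bound remains. We use \eqref{gas} with $\chi=1$. The symmetry $x\to-x$ allows us to replace $e^{-\nu X}\Theta(X)$ by $V(X)=\cosh(\nu X)\Theta(X)$. In the massless regime, $V\geqslant1$ and Lemma~\ref{lem:phase} applies. In the massive regime, $V(X)\geqslant C^{-1}\cos^2(\eta X/\pi)$ by the product formula for $\vartheta_2$, and $e^{-\ir\pi\nu d}=e^{\eta d}\geqslant e^{-\eta m}$. In both cases,
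\begin{equation}
P_m\geqslant e^{-O(m\log m)}\sum_\sigma\int_{\cC^m}V(X)\,G(x)L_\sigma(x)\,\dd^mx,
\end{equation}
with a non-negative integrand.

Let the $\sigma_j$ be uniform and the $x_j$ have the density $\varrho$, projected to $\cC$, all independently. This density is bounded, so Jensen's inequality gives
\begin{equation}
\log P_m\geqslant\EE\log V+\EE\log G+\EE\log L_\sigma-O(m\log m).
\end{equation}
The density of $X$ on $\cC$ is bounded uniformly in $m$, and therefore $\EE\log V\geqslant-C$. With $u=\sech\pi\omega$, the formulas \eqref{logG} and \eqref{ktheta} yield
\begin{equation}
\EE\log G=-\frac{m^2}2\int(1-u)^2\,\dd\mu+O(m),\qquad
\EE\log L_\sigma=-\binom m2\Big(\eta+\int u(1-u)\,\dd\mu\Big).
\end{equation}
For the second equality, we let $\theta\to\pi$. This is justified by dominated convergence, since $|\log k_\theta|\leqslant C+|\log k|$. By \eqref{kappamu}, the two terms add up to $-\kappa m^2+O(m)$.
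\end{proof}

\section{Comparison of the boundary and bulk probabilities}\label{sec:comp}

In this section, we compare both probabilities to a partition function on a rectangle whose size is proportional to $m$. For a set $\cA$ of height functions on a rectangle $B$, we define the normalised weight
\begin{equation}
W(\cA)=e^{-f|B|}\sum_{h\in\cA}w(h).
\end{equation}
Let $B_r=[-r,r]^2$ and $B_r^+=[-r,r]\times[0,r]$. Their \emph{outer boundaries} consist of the sites with $|u|_\infty=r$. For an integer $K\geqslant100$, let $W_{K,m}$ be the normalised weight of the height functions on $B_{Km}^+$ that satisfy $E_m$. Below, $K$ is fixed as $m\to\infty$. The symbols $o(\cdot)$ and $O(\cdot)$ may depend on $K$, but the constants $C$ do not.

\begin{proposition}\label{prop:comp}
Let $\Delta<1$, $m\to\infty$ and $N/m\to\infty$, with $N$ even. If $Q_m$ is any of the three quantities $\BEFP_{N,m}$, $\EFP_{N,m}^{1/2}$ and $P_m^{1/2}$, then
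\begin{equation}\label{comp}
-\frac C{\log K}-o(1)\leqslant\frac1{m^2}\log\frac{Q_m}{W_{K,m}}\leqslant o(1).
\end{equation}
Moreover, $P_m\leqslant W_{K,m}^2$ for all $m$.
\end{proposition}

We prove this proposition in the next three subsections. The tools are classical. They are reflection positivity \cite{FILS}, which was applied to the bulk probability in \cite{CNS}, and the gluing and swapping of height functions \cite{CKP,She}.

\subsection{Reflection positivity and the upper bounds}

\begin{lemma}\label{lem:RP}
Let $h_0$ be a height function on a rectangle $B$ of width $b$. Under $\PP$ or $\PP^+$, the probability that $h$ agrees with $h_0$ on $B$, up to a constant, is at most $w(h_0)e^{-(f-\varepsilon)|B|}$. Here $\varepsilon\to0$ as $N/b\to\infty$, uniformly in $B$ and $h_0$.
\end{lemma}

\begin{proof}
We extend $h_0$ horizontally by repeated reflections in the vertical sides of $B$. Let $\pi_j$ be the largest probability that $h$ agrees with a string of $j$ consecutive copies in this pattern, and set $\pi_0=1$.

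Given the heights on two opposite columns, the two halves of the cylinder are independent, and their laws are mirror images of each other. The Cauchy--Schwarz inequality then gives
\begin{equation}
\pi_{i+j}^2\leqslant\pi_{2i}\,\pi_{2j},\qquad 0\leqslant i,j\leqslant n=\lfloor N/(2b)\rfloor.
\end{equation}
This holds on finite cylinders, and hence in the limit. The sequence $\pi_0,\pi_2,\dots,\pi_{2n}$ is thus log-convex, and $\pi_1^2\leqslant\pi_2\leqslant\pi_{2n}^{1/n}$.

A string of $2n$ copies fills the horizontal band containing $B$, except for fewer than $2b$ columns. By \eqref{band}, we have $\pi_{2n}\leqslant C^{|B|}w(h_0)^{2n}\Lambda_{N,0}^{-|B|/b}$. We take the $2n$-th root, and use $N/(2nb)\to1$ and $N^{-1}\log\Lambda_{N,0}\to f$.
\end{proof}

We sum this estimate over the height functions on $B_{Km}^+$ or $B_{Km}$ that satisfy $E_m$. Such a function on $B_{Km}$ is determined by its two halves, and both satisfy $E_m$. This proves the upper bounds in \eqref{comp} for the two finite-size quantities. Letting $N\to\infty$ at fixed $m$ gives $P_m\leqslant W_{K,m}^2$.

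\subsection{Flattening the outer boundary}

\paragraph{Extension.} Let $h$ be given on a finite set of sites, with the correct parity and $|h(u)-h(v)|\leqslant|u-v|_1$. Then $u\mapsto\min_v(h(v)+|u-v|_1)$ extends it to a height function on $\mathbb Z^2$. Filling a region in this way changes the weight by a factor that is at most exponential in its area.

\paragraph{A coarse-grained energy.} We use the two scales $t=2\lfloor m^{1/4}\rfloor$ and $\ell=t^2$. A \emph{segment} is a set $[i\ell,(i+1)\ell]\times\{jt\}$ or $\{jt\}\times[i\ell,(i+1)\ell]$, with $i,j\in\mathbb Z$. We write $\delta_Ih$ for the height difference between the ends of a segment $I$, and set
\begin{equation}
\cE(h)=\ell t\sum_{I\subset B}|\delta_Ih/\ell|^p.
\end{equation}

\begin{lemma}\label{lem:energy}
For a rectangle $B$ with sides $O(m)$, we have $\sum_hw(h)e^{c_0\cE(h)/2}\leqslant e^{f|B|+o(m^2)}$. In particular, the normalised weight of all the height functions on $B$ is at most $e^{o(m^2)}$.
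\end{lemma}

\begin{proof}
Consider a height function on the tile $[0,\ell]\times[0,t]$ with $h(\ell,0)-h(0,0)=M$. We prescribe $h(\ell+2t,j)=h(0,j)+M$. The heights on the columns $\ell$ and $\ell+2t$ differ by at most $2t$, so we can fill the gap between them. The result is a configuration on a cylinder of perimeter $\ell+2t$ with magnetisation $M$. By \eqref{free}, the total weight of these functions on the tile is at most
\begin{equation}
e^{C\ell}\Lambda_{\ell+2t,M}^t\leqslant\exp\big(\ell t\,(f-c_0|M/\ell|^p+o(1))\big),
\end{equation}
uniformly in $M$.

The tiles above the horizontal segments cover $B$ up to an area $o(m^2)$. Summing independently over the tiles gives $\sum_hw(h)e^{c_0\cE'(h)}\leqslant e^{f|B|+o(m^2)}$, where $\cE'$ is the horizontal part of $\cE$. The same holds for the vertical part. The Cauchy--Schwarz inequality ends the proof.
\end{proof}

\begin{lemma}\label{lem:flat}
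For all large $m$, there are integers $r\in[m,Km]$ and $D\geqslant0$, and a set $\cA$ of height functions on $B_r^+$, with the following properties. Each $h\in\cA$ satisfies $E_m$ and has oscillation at most $D$ on the outer boundary. Moreover,
\begin{equation}
rD\leqslant\frac{Cm^2}{\log K},\qquad W(\cA)\geqslant W_{K,m}\exp\Big(-\frac{Cm^2}{\log K}\Big).
\end{equation}
\end{lemma}

\begin{proof}[Proof in the massive regime]
By Theorem~\ref{sharp}, we have $W_{K,m}\geqslant P_m^{1/2}\geqslant e^{-\kappa m^2}$ for large $m$. By Lemma~\ref{lem:energy}, at least half of $W_{K,m}$ is therefore carried by functions with $\cE(h)\leqslant C_1m^2$, where $C_1=2(\kappa+1)/c_0$.

For such a function and $r\in t\mathbb Z\cap[m,Km]$, let $D_r$ be the oscillation on the outer boundary of $B_r^+$. It is at most $6\ell$ plus the sum of $|\delta_Ih|$ over the segments in this boundary. As $p=1$, we obtain $t\sum_rD_r\leqslant C_1m^2+o(m^2)$. Since $t\sum_r1/r\to\log K$, some $r$ satisfies $rD_r\leqslant2C_1m^2/\log K$.

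A single value of $r$ works for a fraction at least $1/(Km)$ of the weight. Let $\cA$ be the set of restrictions of these functions to $B_r^+$. The rest of $B_{Km}^+$ consists of three rectangles, which contribute at most $e^{o(m^2)}$ by Lemma~\ref{lem:energy}. Thus, $W(\cA)\geqslant W_{K,m}e^{-o(m^2)}$.
\end{proof}

\begin{proof}[Proof in the massless regime]
We take $r=Km$, and truncate the height functions with the profile
\begin{equation}
\phi_0(u)=2m\min\Big(1,\frac{\log(Km/|u|_\infty)}{\log K}\Big),\qquad\int_{B_r^+}|\nabla\phi_0|^2=\frac{16m^2}{\log K}.
\end{equation}
Its gradient is parallel to an axis and has norm at most $\frac12$. The proof consists of three steps.

First, we construct tilted squares. Given $y\in[-1,1]$, we choose an even $M$ with $|M-yt|\leqslant1$. The partition function of the $t\times t$ torus in this sector is at least $\Lambda_{t,M}^t$. We unroll the torus to a square block, and fix the boundary increments that carry the largest weight. This loses a factor of at most $4^t$. We then tile an $\ell\times\ell$ square with independent blocks of this kind, reflecting every second row of blocks in a horizontal line. The resulting height functions satisfy $h(u)-h(0)=yu_1+O(t)$. Their total weight is at least $\exp(\ell^2(f(y)-o(1)))$, uniformly in $y$. A rotation gives vertical slopes.

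Second, we approximate $\phi_0$. We place $\ell\times\ell$ squares in $B_r^+$ on a grid, separated by corridors whose width is a large constant multiple of $t$. We discard those that meet a line where $\phi_0$ is not smooth. The uncovered area is $o(m^2)$. On each remaining square, $\phi_0$ is affine up to $O(\ell^2/m)=O(1)$. We fill the square with the family of the corresponding slope, shifted to lie within $O(t)$ of $\phi_0$. The corridors are wide enough for the extension property to apply, because $\phi_0$ is $\frac12$-Lipschitz. By \eqref{free}, we obtain a set $\Phi$ of height functions on $B_r^+$ with
\begin{equation}
\phi=\phi_0+O(\ell)\quad\text{for all }\phi\in\Phi,\qquad W(\Phi)\geqslant\exp\Big(-\frac{Cm^2}{\log K}-o(m^2)\Big).
\end{equation}

Third, we truncate. Let $h$ satisfy $E_m$, with $h(0,0)=0$, and let $\phi\in\Phi$. The sets $\Sigma_a=\{h=\phi+a\}$, with $a=0,2,\dots,2t$, are disjoint. We choose one with $O(m^2/t)=o(m^2)$ sites, and define the height functions
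\begin{equation}
h'=\min(h,\phi+a),\qquad h''=\max(h,\phi+a).
\end{equation}
The difference $h-\phi-a$ is even and changes by at most $2$ between neighbours. Its sign is thus constant on each connected component of the complement of $\Sigma_a$. In particular, the product of the two weights is unchanged on each unit square that avoids $\Sigma_a$, and
\begin{equation}
w(h)w(\phi)\leqslant e^{o(m^2)}w(h')w(h'').
\end{equation}
The pair $(h,\phi)$ can be recovered from $(h',h'',a)$ and one sign for each component. There are at most $4|\Sigma_a|+1$ components, and $O(m)$ possible additive constants for $h''$. We sum over all pairs, and bound the sum over $h''$ by Lemma~\ref{lem:energy}. The functions $h'$ then have a normalised weight of at least $W_{K,m}W(\Phi)e^{-o(m^2)}$.

On $[0,m]\times\{0\}$, we have $0\leqslant h\leqslant m\leqslant\phi$, so $h'$ satisfies $E_m$. On the outer boundary, $h'\leqslant O(\ell)$. We repeat the operation with $\max(h',-\phi-a)$, at the cost of another factor $W(\Phi)e^{-o(m^2)}$. This gives the set $\cA$, with $D=O(\ell)$.
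\end{proof}

\subsection{Gluing and the lower bounds}

\paragraph{Flatness.} Let $B$ be a rectangle with sides between $m$ and $O(m)$. We claim that, under $\PP$ or $\PP^+$, the oscillation of $h$ on $B$ is at most some integer $D'=o(m)$, with probability at least $\frac12$.

By Lemmas~\ref{lem:RP} and \ref{lem:energy}, the expectation of $e^{c_0\cE/2}$ is $e^{o(m^2)}$. Hence $\cE=o(m^2)$ with probability at least $\frac12$. On this event, $t\sum_I|\delta_Ih|=o(m^2)$, where for $p=2$ we use the Cauchy--Schwarz inequality. Suppose that two heights in the same row differ by at least $\varepsilon m$, with $0<\varepsilon\leqslant1$ fixed. In each row within a distance $\varepsilon m/4$, the corresponding heights differ by at least $\varepsilon m/2$. For large $m$, this forces $t\sum_I|\delta_Ih|\geqslant\varepsilon^2m^2/20$, a contradiction. Columns are treated alike, and the claim follows.

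\paragraph{The boundary probability.} We take $r$, $D$ and $\cA$ from Lemma~\ref{lem:flat}, and note that $D\leqslant Cm$. We apply the claim to $B_{2r+2D}^+$ and set $r'=r+2D+D'+1$.

We condition $\PP^+$ on the heights on the outer boundary of $B_{r'}^+$. With probability at least $\frac12$, their oscillation is at most $D'$. The conditional law inside is proportional to $w$. By Lemma~\ref{lem:energy}, its normalisation is at most $\exp(f|B_{r'}^+|+o(m^2))$. After a suitable shift, each element of $\cA$ extends to match the prescribed heights, because all differences between the two outer boundaries are at most $r'-r$. The added area is at most $CrD+o(m^2)$. Therefore,
\begin{equation}
\BEFP_{N,m}\geqslant\tfrac12\,W(\cA)\,e^{-CrD-o(m^2)}\geqslant W_{K,m}\exp\Big(-\frac{Cm^2}{\log K}-o(m^2)\Big).
\end{equation}

\paragraph{The bulk probability.} Two elements of $\cA$ with the same bottom row combine into a height function on $B_r$. It satisfies $E_m$ and has oscillation at most $2D$ on the outer boundary. There are at most $4^r$ bottom rows. By the Cauchy--Schwarz inequality, these functions have a normalised weight of at least $4^{-r}W(\cA)^2$. The same gluing, now in $B_{r'}$ and under $\PP$, gives the lower bound for $\EFP_{N,m}$.

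The lower bound for $P_m$ follows by choosing $N\geqslant m^2$ so large that $|\EFP_{N,m}-P_m|\leqslant e^{-m^3}$, since $W_{K,m}\geqslant e^{-O(m^2)}$. This completes the proof of Proposition~\ref{prop:comp}.\hfill$\square$

\subsection{Proof of the theorem}

By letting $K\to\infty$ in Proposition~\ref{prop:comp}, we obtain
\begin{equation}
2\log\BEFP_{N,m}=\log P_m+o(m^2),\qquad\log\EFP_{N,m}=\log P_m+o(m^2).
\end{equation}
Theorem~\ref{main} is thus reduced to $m^{-2}\log P_m\to-\kappa$. By Theorem~\ref{sharp} and Proposition~\ref{prop:upper}, it remains to prove the lower bound at a point $\nu_0\in[\frac12,1)$.

We choose a disc $U$, with closure in $\Omega$, that contains $\frac14$ and $\nu_0$. The functions
\begin{equation}
u_m(\nu)=m^{-2}\log|P_m(\nu)|+\re\kappa(\nu)
\end{equation}
are subharmonic on $\Omega$. By Proposition~\ref{prop:upper}, we have $u_m\leqslant\varepsilon_m$ on $\overline U$, with $\varepsilon_m\to0$. By Theorem~\ref{sharp}, $u_m(\frac14)\to0$.

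Let $J\subset U\setminus\{\frac14\}$ be a closed real interval of positive length centred at $\nu_0$. Let $\omega_J>0$ be its harmonic measure in $U\setminus J$, seen from $\frac14$. The maximum principle gives
\begin{equation}
u_m(\tfrac14)\leqslant\omega_J\max_Ju_m+(1-\omega_J)\varepsilon_m.
\end{equation}
Hence, there are points $\nu_m\in J$ with $u_m(\nu_m)\geqslant-o(1)$. These points are real, so the inequality $P_m\leqslant W_{K,m}^2$ applies to them.

We now return from $\nu_m$ to $\nu_0$. As functions of $\log c$, both $f$ and $|B|^{-1}\log w(h)$ are $1$-Lipschitz. Since $|B_{Km}^+|=2K^2m^2$, we find
\begin{equation}
\liminf_{m\to\infty}\frac{2\log W_{K,m}(\nu_0)}{m^2}\geqslant-\max_J\kappa-8K^2\max_{\nu\in J}\Big|\log\frac{c(\nu)}{c(\nu_0)}\Big|,\qquad c(\nu)=2\cos\frac{\pi\nu}2.
\end{equation}
The left-hand side does not depend on $J$. Shrinking $J$ to $\nu_0$ shows that it is at least $-\kappa(\nu_0)$. Proposition~\ref{prop:comp} then yields
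\begin{equation}
\liminf_{m\to\infty}\frac{\log P_m(\nu_0)}{m^2}\geqslant-\kappa(\nu_0)-\frac{2C}{\log K}.
\end{equation}
Letting $K\to\infty$ proves Theorem~\ref{main}.\hfill$\square$

\section{Conclusion}\label{sec:concl}

We determined the Gaussian decay rates of the boundary and bulk emptiness formation probabilities throughout the disordered and antiferroelectric regimes. The boundary rate is always half of the bulk rate. This answers the question of \cite{MHC} for the leading coefficient, and proves the leading term of the conjecture of \cite{KLNS}.

Our results are asymptotic, and they concern periodic chains of even length. We have not found a finite-size product formula away from $\Delta=-\frac12$. We have not treated the regime where $m/N$ stays positive either. The formulas of \cite{MHC} show that the rate then depends on this ratio.

The subleading terms also remain open. The full conjecture of \cite{KLNS} states that $P_m e^{\kappa m^2}$ behaves as a constant times $m^{-\gamma}$, with $\gamma=\frac1{12}+\frac{\nu^2}{3(1-\nu)}$. The exact formula \eqref{gas} turns this into a question about the fluctuations of a log-gas. For the boundary probability, \cite{MHC} finds a term linear in $m$ at $\Delta=-\frac12$. Computing this term for general $\Delta$ lies beyond the precision of Section~\ref{sec:comp}.

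\appendix
\section{Other expressions for the rate}\label{app}

\paragraph{The predicted formula.} For $0<\nu<1$ and $\zeta=\pi\nu$, the limit of $m^{-2}\log P_m$ predicted in \cite[eq.~(1.3)]{KMST3} is
\begin{equation}\label{pred}
\log\frac\pi\zeta+\frac12\int_{\mathbb R-\ir0}\frac{\dd\omega}\omega\,\frac{\sinh\frac{\omega(\pi-\zeta)}2\,\cosh^2\frac{\omega\zeta}2}{\sinh\frac{\pi\omega}2\,\sinh\frac{\omega\zeta}2\,\cosh\omega\zeta}.
\end{equation}
The density of $\mu$ is $\mu'(\omega)=\omega^{-1}(\coth\frac{\pi\omega}2-\coth\frac{\pi\omega}{2\nu})$. After the substitution $\omega\to\omega/\nu$, the integrand of \eqref{pred} becomes $\mu'-\frac12(1-\sech\pi\omega)\mu'$. Frullani's integral for $\coth x-1/x$ gives $\frac12\int_{\mathbb R-\ir0}\mu'\,\dd\omega=\log\nu$. By \eqref{kappamu}, the expression \eqref{pred} equals $-\kappa$.

\paragraph{Special values.} For $0<b<1$, the function $\log|\sinh(bz)/\tanh(z/4)|$ is harmonic in the strip $|\im z|<\pi$ and grows at most linearly. On the boundary of the strip, $|\tanh(z/4)|=1$. The Poisson formula at $z=0$ therefore gives
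\begin{equation}
\int_{-\infty}^\infty\varrho(x)\log|\sinh b(x+\ir\pi)|\,\dd x=\log4b.
\end{equation}
For $\nu=\frac12$, we have $g(x)=|\sinh\frac12(x+\ir\pi)|$, and hence $\kappa=\frac12\log2$. For $\nu=\frac13$, we have $g(x)=\frac43|\sinh\frac13(x+\ir\pi)|^2$, and hence $\kappa=\frac32\log\frac43$. These values agree with \cite{STN} and \cite{KMST2,MHC}.

\begin{thebibliography}{99}
\small
\bibitem{MHC} A.~Morin-Duchesne, C.~Hagendorf and L.~Cantini, \emph{Boundary emptiness formation probabilities in the six-vertex model at $\Delta=-\frac12$}, arXiv:1911.08972.
\bibitem{STN} M.~Shiroishi, M.~Takahashi and Y.~Nishiyama, \emph{Emptiness formation probability for the one-dimensional isotropic XY model}, J.~Phys.~Soc.~Jpn.~70 (2001) 3535.
\bibitem{KMST2} N.~Kitanine, J.M.~Maillet, N.A.~Slavnov and V.~Terras, \emph{Emptiness formation probability of the XXZ spin-$\frac12$ Heisenberg chain at $\Delta=\frac12$}, J.~Phys.~A 35 (2002) L385.
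\bibitem{KMST3} N.~Kitanine, J.M.~Maillet, N.A.~Slavnov and V.~Terras, \emph{Large distance asymptotic behaviour of the emptiness formation probability of the XXZ spin-$\frac12$ Heisenberg chain}, J.~Phys.~A 35 (2002) L753, arXiv:hep-th/0210019.
\bibitem{KLNS} V.E.~Korepin, S.~Lukyanov, Y.~Nishiyama and M.~Shiroishi, \emph{Asymptotic behavior of the emptiness formation probability in the critical phase of XXZ spin chain}, Phys.~Lett.~A 312 (2003) 21.
\bibitem{CNS} N.~Crawford, S.~Ng and S.~Starr, \emph{Emptiness formation probability}, Commun.~Math.~Phys.~345 (2016) 881.
\bibitem{AK} A.G.~Abanov and B.A.~Khanikati, \emph{Emptiness formation in quantum fluids: a hydrodynamic solution}, arXiv:2611.21581.
\bibitem{Bax} R.J.~Baxter, \emph{Exactly Solved Models in Statistical Mechanics}, Academic Press (1982).
\bibitem{LW} E.H.~Lieb and F.Y.~Wu, \emph{Two-dimensional ferroelectric models}, in Phase Transitions and Critical Phenomena, vol.~1, Academic Press (1972).
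\bibitem{DKKMT} H.~Duminil-Copin, K.K.~Kozlowski, D.~Krachun, I.~Manolescu and T.~Tikhonovskaia, \emph{On the six-vertex model's free energy}, Commun.~Math.~Phys.~395 (2022) 1383, arXiv:2012.11675.
\bibitem{KMT} N.~Kitanine, J.M.~Maillet and V.~Terras, \emph{Correlation functions of the XXZ Heisenberg spin-$\frac12$ chain in a magnetic field}, Nucl.~Phys.~B 567 (2000) 554.
\bibitem{KMST1} N.~Kitanine, J.M.~Maillet, N.A.~Slavnov and V.~Terras, \emph{Spin-spin correlation functions of the XXZ-$\frac12$ Heisenberg chain in a magnetic field}, Nucl.~Phys.~B 641 (2002) 487.
\bibitem{JMMN} M.~Jimbo, K.~Miki, T.~Miwa and A.~Nakayashiki, \emph{Correlation functions of the XXZ model for $\Delta<-1$}, Phys.~Lett.~A 168 (1992) 256.
\bibitem{JM} M.~Jimbo and T.~Miwa, \emph{Quantum KZ equation with $|q|=1$ and correlation functions of the XXZ model in the gapless regime}, J.~Phys.~A 29 (1996) 2923.
\bibitem{Koz} K.K.~Kozlowski, \emph{On condensation properties of Bethe roots associated with the XXZ chain}, Commun.~Math.~Phys.~357 (2018) 1009, arXiv:1508.05741.
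\bibitem{BB} J.~Borcea and P.~Br\"and\'en, \emph{Applications of stable polynomials to mixed determinants: Johnson's conjectures, unimodality, and symmetrized Fischer products}, Duke Math.~J.~143 (2008) 205.
\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.H.~Lieb and B.~Simon, \emph{Phase transitions and reflection positivity I}, Commun.~Math.~Phys.~62 (1978) 1.
\bibitem{CKP} H.~Cohn, R.~Kenyon and J.~Propp, \emph{A variational principle for domino tilings}, J.~Amer.~Math.~Soc.~14 (2001) 297.
\bibitem{She} S.~Sheffield, \emph{Random Surfaces}, Ast\'erisque 304 (2005).
\end{thebibliography}

\end{document}
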